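\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\NN}{[\![1,N]\!]}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\indiq}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vip}{\vskip.18cm}

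\begin{document}

\title[The Keller-Segel particle system through explosion]{Collisions of the Keller-Segel particle system, before and after explosion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H10, 60K35, 60J46}
\keywords{Keller-Segel equation, Stochastic particle systems, Bessel processes, Collisions, Coalescence}

\begin{abstract}
Consider $N$ planar Brownian particles attracting each other with a force $\theta/(Nr)$ at distance $r$. For $\theta\geq 2$ and $N>3\theta$, Fournier and Tardy found the sizes of the collisions that occur up to explosion. We classify the collisions for every $N\geq 2$, every $\theta>0$, every initial configuration and all times. We first prove that the regularized systems converge on the whole time half-line to the coalescing dynamics conjectured by Fournier and Jourdain. We then attach an explicit number $D(\pi)$ to each partition $\pi$ of the particles. The pattern $\pi$ can be observed if and only if $D(\pi)<2$, and its set of occurrence times then has Hausdorff dimension $1-D(\pi)/2$. We also determine which patterns accumulate at any given collision. At explosion, exactly one cluster is created, it has the critical size, and no other particles are in contact. Every later coalescence is minimal in the same sense.
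\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Informal definition of the model}
Let $N\geq 2$ and $\theta>0$, and put $\alpha=\theta/N$ and $E=(\rr^2)^N$. The particle system attached to the chemotaxis model of Keller and Segel \cite{ks} is formally the $E$-valued solution of
\begin{equation}\label{EDS}
\dd X^i_t=\dd B^i_t-\alpha\sum_{j\neq i}\frac{X^i_t-X^j_t}{\|X^i_t-X^j_t\|^2}\,\dd t,\qquad i\in\NN,
\end{equation}
where $B$ is a $2N$-dimensional Brownian motion. The particles do meet, and the drift need not be integrable in time, so \eqref{EDS} requires an interpretation. Fournier and Tardy \cite{ft} use a Dirichlet form. We will smooth the kernel and pass to the limit, which gives the same process for as long as theirs exists.

\subsection{Motivation and informal presentation of the results}
Assume that $\theta\geq2$ and $N>3\theta$, and let $k_0=\lceil 2N/\theta\rceil$. The main result of \cite[Theorem 5]{ft} says the following. The system explodes at a finite time $\zeta$. The limit $X_{\zeta-}$ exists, and contains a cluster of $k_0$ particles but no larger one. Before $\zeta$, a collision can only involve $2$ particles, $k_0-1$ particles or, for some parameters, $k_0-2$ particles. Within the final cluster, each collision is preceded by infinitely many collisions of the next smaller possible size.

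\vip
Several questions remain. What happens if $N\leq3\theta$? Is the final cluster unique? Which collisions can take place at the same instant, and how large are the sets of collision times? Above all, what happens after $\zeta$? On this last point, Fournier and Jourdain conjectured in the final section of \cite{fj} that regularized systems converge to a dynamics in which groups of at least $k_0$ particles stick together and then move as heavier particles. The problem is raised again in \cite[Subsection 1.8]{ft}. We prove this conjecture and answer the other questions, with no restriction on the parameters.

\subsection{Sets of configurations}
From now on $k_0=\max\{2,\lceil 2/\alpha\rceil\}$, so that $k_0\leq N$ if and only if $\theta\geq2$. A set $K\subset\NN$ is \emph{heavy} if $|K|\geq k_0$ and \emph{light} otherwise. For two partitions of $\NN$, we write $\pi\leq\rho$ if each block of $\pi$ lies in a block of $\rho$. The partition into singletons is $\bo$. A partition is \emph{stable} if all its light blocks are singletons. An \emph{elementary merger} of a stable partition unites either $k_0$ singletons, or a heavy block and exactly one other block.

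\vip
The \emph{pattern} $\bp(x)$ of $x\in E$ is the partition in which $i$ and $j$ share a block if and only if $x^i=x^j$. Breaking its light blocks into singletons gives a stable partition $\bs(x)$. For any partition $\pi$ and any stable $\sigma$, we set
$$
\Lambda_\pi=\{x:\bp(x)=\pi\},\quad V_\pi=\{x:\bp(x)\geq\pi\},\quad G_\pi=\{x:\bp(x)\leq\pi\},\quad \cX_\sigma=\{x:\bs(x)=\sigma\}.
$$
Thus $V_\pi$ is a linear subspace of $E$, $G_\pi$ is open, $\Lambda_\pi=V_\pi\cap G_\pi$, and $\cX_\sigma$ is open in $V_\sigma$. The sets called $E_2$ and $E_{k_0}$ in \cite{ft} are $\Lambda_\bo$ and $\cX_\bo$.

\subsection{Some Bessel dimensions}
For $K\subset\NN$ nonempty, let
$$
S_K(x)=\frac1{|K|}\sum_{i\in K}x^i,\qquad R_K(x)=\sum_{i\in K}\|x^i-S_K(x)\|^2.
$$
As observed in \cite{hs,fj,ft}, if the particles in $K$ feel only each other, then $R_K$ is formally a squared Bessel process of dimension $d(|K|)$. Here, for a partition $\pi$,
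$$
d(k)=(k-1)(2-\alpha k),\qquad\hbox{and we set}\qquad D(\pi)=\sum_{K\in\pi,\ K\ \mathrm{light}}d(|K|).
$$
For $k\geq2$, we have $d(k)>0$ if and only if $k<k_0$. Hence $D(\pi)\geq0$, with equality exactly when $\pi$ is stable.

\subsection{Regularized systems and Dirichlet spaces}
A \emph{cutoff} is a function $q:(0,\infty)\to[0,1]$ such that $\kappa_q(z)=q(\|z\|)z/\|z\|^2$ extends smoothly to $\rr^2$. We denote by $\PP^q_x$ the law of the solution of the well-posed equation
\begin{equation}\label{EDSq}
X_t=x+B_t+\int_0^tb_q(X_s)\,\dd s,\qquad b^i_q(x)=-\alpha\sum_{j\neq i}\kappa_q(x^i-x^j).
\end{equation}
We write $q_n\to1$ when the convergence holds in $C^1_{loc}((0,\infty))$. The regularization used in \cite{fj} is $q(r)=r^2/(r^2+\e^2)$ with $\e\to0$.

\vip
Let $\sigma$ be stable. We give $V_\sigma$ the Euclidean structure inherited from $E$ and set
$$
\bm_\sigma(x)=\prod_{i<j,\ i\not\sim_\sigma j}\|x^i-x^j\|^{-2\alpha},\qquad\mu_\sigma(\dd x)=\bm_\sigma(x)\dd x,\qquad \cE_\sigma(f,f)=\frac12\int_{\cX_\sigma}\|\nabla f\|^2\dd\mu_\sigma,
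$$
where $i\sim_\sigma j$ means that $i$ and $j$ share a block of $\sigma$. The density $\bm_\sigma$ is locally integrable on $\cX_\sigma$ (Lemma~\ref{A1}) and locally bounded below. Hence $\cE_\sigma$ is closable on $C_c^\infty(\cX_\sigma)\subset L^2(\mu_\sigma)$, and its closure $(\cE_\sigma,\cF_\sigma)$ is a regular Dirichlet space in the sense of \cite{fot}. It is the form associated with the following equations for the positions $Z^K$ of the blocks $K\in\sigma$, where the $W^K$ are independent planar Brownian motions:
\begin{equation}\label{EDSm}
\dd Z^K_t=\frac{\dd W^K_t}{\sqrt{|K|}}-\alpha\sum_{L\in\sigma,\ L\neq K}|L|\frac{Z^K_t-Z^L_t}{\|Z^K_t-Z^L_t\|^2}\,\dd t .
\end{equation}
These are the equations proposed in \cite{fj}. For $N>\theta$, a $KS(\theta,N)$-process in the sense of \cite[Proposition 2]{ft} is a diffusion on $\cX_\bo$ with Dirichlet space $(\cE_\bo,\cF_\bo)$ whose marginals at positive times have densities when it starts in $\Lambda_\bo$.

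\subsection{Main results}
Let $X$ be the canonical process on $\Omega=C(\rr_+,E)$, and put
$$
\Sigma_t=\bs(X_t),\qquad\zeta=\inf\{t\geq0:\Sigma_t\neq\Sigma_0\},\qquad\cZ_\pi=\{t>0:\bp(X_t)=\pi\}.
$$

\begin{thm}\label{process}
Let $N\geq2$ and $\theta>0$. There are laws $(\PP_x)_{x\in E}$ on $\Omega$ such that $\PP^{q_n}_{x_n}\to\PP_x$ weakly whenever $q_n\to1$ and $x_n\to x$. They depend continuously on $x$ and form a strong Markov process with the following properties.

\vip
(i) Almost surely, $\Sigma$ is nondecreasing and right-continuous, and $\bp(X_t)=\Sigma_t$ for a.e.\ $t$.

\vip
(ii) For each stable $\sigma$, the process killed on leaving $\cX_\sigma$ is $\mu_\sigma$-symmetric, with Dirichlet space $(\cE_\sigma,\cF_\sigma)$. Started in $\Lambda_\sigma$, it solves \eqref{EDSm} until it leaves $\Lambda_\sigma$.

\vip
(iii) If $N>\theta$ and $x\in\Lambda_\bo$, every $KS(\theta,N)$-process started at $x$ has the law of $X$ killed at $\zeta$.

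\vip
(iv) If $\theta<2$, then $\Sigma\equiv\bo$. If $\theta\geq2$, all the particles eventually form one cluster. More precisely, $\PP_x(\Sigma_t\neq\{\NN\})\leq R_{\NN}(x)/(2t)$ for all $t>0$.
\end{thm}

The next theorem is the classification of collisions.

\begin{thm}\label{main}
Let $N\geq2$, $\theta>0$ and $x\in E$. For any partition $\pi$,
\begin{equation}\label{crit}
\PP_x(\cZ_\pi\neq\emptyset)>0\quad\Longleftrightarrow\quad D(\pi)<2\ \hbox{ and }\ \pi\geq\bs(x).
\end{equation}
Moreover, $\PP_x$-a.s., the following statements hold for all $\pi$.

\vip
(i) Every open interval that meets $\cZ_\pi$ meets it in a set of Hausdorff dimension $1-D(\pi)/2>0$. In particular, $\cZ_\pi$ has no isolated point.

\vip
(ii) At every jump time $t$ of $\Sigma$, the partition $\Sigma_t$ is an elementary merger of $\Sigma_{t-}$, and $\bp(X_t)=\Sigma_t$.

\vip
(iii) For every $t>0$ such that $\bp(X_t)\neq\pi$, the set $\cZ_\pi$ accumulates at $t$ from the left if and only if
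$$
D(\pi)<2\quad\hbox{and}\quad\Sigma_{t-}\leq\pi<\bp(X_t).
$$
It accumulates at $t$ from the right if and only if the same holds with $\Sigma_t$ in place of $\Sigma_{t-}$.
\end{thm}

As in \cite{ft}, we say that there is a $K$-collision at time $t$ if $K$ is a block of $\bp(X_t)$. By Theorem~\ref{process}-(iii) and \cite[Lemma 1]{ft}, the following statement contains \cite[Theorem 5]{ft}.

\begin{cor}\label{coro}
Let $\theta\geq2$, $N\geq2$ and $x\in\cX_\bo$. Then $\PP_x$-a.s., $\zeta<\infty$, and $\bp(X_\zeta)$ consists of one block $K_0$ of size $k_0$ and $N-k_0$ singletons. Let $2\leq|K|<k_0$. If $d(|K|)\geq2$, there is no $K$-collision at a positive time. If $d(|K|)<2$, the set of $K$-collision times in $(0,\zeta)$ has Hausdorff dimension $1-d(|K|)/2$ in every open interval that it meets. It accumulates from the left at every $L$-collision time in $(0,\zeta]$, for every $L\supsetneq K$.
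\end{cor}

\subsection{Comments}
For $k\geq3$, the inequality $d(k)<2$ is equivalent to $2N/\theta<k+1+2/(k-2)$. The right-hand side is at least $6$, with equality for $k=3$ and $k=4$. So when $\theta\geq 2$ and $N<3\theta$, \emph{every} size from $2$ to $k_0-1$ occurs just before explosion. The gap discovered in \cite{ft} opens exactly at $N=3\theta$, where $k_0=6$ and the only sizes before $\zeta$ are $2$ and $5$. When $N\leq\theta$, every collision is a coalescence of two blocks. When $N>\theta$, binary collision times have dimension $\theta/N$.

\vip
Simultaneous collisions do occur. Take $N=200$ and $\theta=4.04$, an example from \cite{ft}. Then $k_0=100$, $d(2)=1.9596$, $d(98)=1.9788$ and $d(99)=0.0196$. Exactly seven kinds of collision are possible before explosion:
$$
\begin{array}{c|ccccccc}
\hbox{sizes}&99&99,99&2&98&99,2&99,98&99,99,2\\ \hline
\hbox{dimension}&0.9902&0.9804&0.0202&0.0106&0.0104&0.0008&0.0006
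\end{array}
$$

The number $N$ is fixed throughout, and we prove nothing about the mean-field limit after blow-up. Also, our uniqueness statement concerns limits of \eqref{EDSq}, and not solutions of a singular equation.

\subsection{References}
Solutions of \eqref{EDS} up to the first triple collision are built in \cite{fj}, where the case $N=2$ is studied in detail. Dirichlet forms were brought to the problem by Cattiaux and P\'ed\`eches \cite{cp}. Besides \cite{ft}, the closest work is the recent paper of Tardy \cite{t2}. He interprets \eqref{EDS} by a principal value and proves existence, uniqueness in law and the Feller property \emph{up to explosion}, for $N>3\theta$ and outside a discrete set of values of $N/\theta$. Semigroups and heat kernel bounds far from the blow-up regime are obtained in \cite{bk}. Coalescing particle systems serve as numerical schemes in \cite{hs,zf}. For the P.D.E., the continuation after blow-up appears to depend on the regularization \cite{ds}, whereas the limit in Theorem~\ref{process} does not depend on the cutoffs. Hausdorff dimensions of collision times for one-dimensional repulsive systems are computed in \cite{ha,ahm}.

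\subsection{Originality and borrowed ideas}
Several tools come from earlier work. The symmetrization in Lemma~\ref{tight} is classical for this model, see \cite{fj,t1}. Lemma~\ref{girsanov} is a version of the decoupling of \cite[Section 7]{ft}. The use of the arithmetic-geometric mean inequality in Lemma~\ref{A1} is taken from \cite[Proposition A.1]{ft}. Muckenhoupt weights were applied to interacting Bessel processes by Andres and von Renesse \cite{avr}, and their relevance to the subcritical attractive log gas is pointed out in \cite{bkm}.

\vip
To our knowledge, two arguments are new: the computation of the limiting drift inside a collapsed cluster (Proposition~\ref{limit}), and the scale-by-scale estimate (Proposition~\ref{scale}). The latter replaces the spherical process of \cite{ft} and needs no distinction of cases according to $N$ and $\theta$.

\subsection{Plan of the paper}
Section~\ref{nota} collects notation and Section~\ref{ideas} sketches the proofs. Limit points of \eqref{EDSq} are studied in Section~\ref{seclim} and identified in Section~\ref{secconstr}, which proves Theorem~\ref{process}. Section~\ref{secgir} decouples distant groups, Section~\ref{sechit} gives hitting estimates, and Section~\ref{secconc} proves Theorem~\ref{main} and Corollary~\ref{coro}. The classical results that we quote are stated in Appendix~\ref{app}.

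\section{Notation}\label{nota}

We put $\cM_t=\sigma(X_s,s\leq t)$, augmented in the usual way when the strong Markov property is used, and $\tau_U=\inf\{t\geq0:X_t\notin U\}$. We write $U\Subset G$ when $U$ is open with compact closure in $G$. The orthogonal projection $\Pi_\pi$ on $V_\pi$ replaces $x^i$ by $S_K(x)$ for $i\in K\in\pi$, and
$$
R_\pi(x)=\|x-\Pi_\pi x\|^2=\sum_{K\in\pi}R_K(x).
$$
We also set $G_K=\{x:x^i\neq x^j\hbox{ for all }i\in K,\ j\notin K\}$. By continuity,
\begin{equation}\label{usc}
\bp(y)\leq\bp(x)\quad\hbox{and}\quad\bs(y)\leq\bs(x)\qquad\hbox{for all $y$ close enough to $x$}.
\end{equation}
For $\sigma$ stable, the set $\partial\cX_\sigma=V_\sigma\setminus\cX_\sigma=\{x:\bs(x)>\sigma\}$ is closed.

\vip
For $q$ a cutoff, or $q\equiv1$, let $g_q(r)=\exp(2\alpha\int_r^1q(s)\dd s/s)$. Then $\nabla\log g_q(\|z\|)=-2\alpha\kappa_q(z)$, and
\begin{equation}\label{gq}
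1\leq g_q(r)/g_q(r')\leq(r'/r)^{2\alpha}\qquad\hbox{for }0<r\leq r'.
\end{equation}
Given $q_n\to1$, we abbreviate $b_{q_n},\kappa_{q_n},g_{q_n}$ to $b_n,\kappa_n,g_n$. We have $g_n(r)\to r^{-2\alpha}$, and $\kappa_n$ tends to $\kappa(z)=z/\|z\|^2$ in $C^1_{loc}(\rr^2\setminus\{0\})$. Finally, $\cP(x)$ is the set of all weak limits of sequences $\PP^{q_n}_{x_n}$ with $q_n\to1$ and $x_n\to x$.

\section{Main ideas of the proofs}\label{ideas}

This section is informal and is not used later.

\subsection{Stickiness}
A sum $\sum_i\varphi(X^i)$ has a bounded drift, whatever the cutoff. The unlabeled configuration therefore moves slowly, and so do the labeled particles, since their paths are continuous. This gives tightness on $\rr_+$. In the limit, $R_K$ is a nonnegative semimartingale whose drift must vanish on its zero set. This determines the total attraction inside a collapsed cluster. It is unattainable for a light cluster, and it makes $R_K$ essentially a supermartingale for a heavy one.

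\subsection{Identification of the limit}
Between two coalescences, the process is well approximated by a reversible diffusion in $V_\sigma$. The invariant densities of these diffusions satisfy a Muckenhoupt condition uniformly in the cutoff. Their resolvents are thus equicontinuous, and converge to that of $\cE_\sigma$.

\subsection{Collisions}
Near $\Lambda_\pi$, the blocks of $\pi$ are essentially independent, so $R_\pi$ behaves like a squared Bessel process of dimension $D(\pi)$. This explains \eqref{crit} and the Hausdorff dimensions. To reach $\Lambda_\rho$, the process has to cross infinitely many dyadic scales. At each of them, it has a fixed positive chance to show any prescribed pattern $\pi$ with $\Sigma_{t-}\leq\pi<\rho$ and $D(\pi)<2$, so it shows all of them. A coalescence cannot be undone, so there can be no stable partition strictly between $\Sigma_{t-}$ and $\bp(X_t)$. This forces every coalescence to be minimal.

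\section{Tightness and limit points}\label{seclim}

\begin{lemma}\label{tight}
There is $C=C(N,\theta)$ such that for all cutoffs $q$, all $x\in E$ and all $t,r>0$,
$$
\PP^q_x\Big(\sup_{s\leq t}\|X_s-x\|>r\Big)\leq Ct^2/r^4.
$$
The laws $\PP^q_x$, with $q$ arbitrary and $x$ in a bounded set, form a tight family. In particular $\cP(x)$ is nonempty, and its elements satisfy the same bound.
\end{lemma}

\begin{proof}
Take $\psi:\rr^2\to[0,1]$ smooth, with $\psi(0)=0$ and $\psi=1$ outside the unit disc. Put $\varphi(z)=\prod_j\psi((z-x^j)/r)$ and $F(y)=\sum_i\varphi(y^i)$. Since $\kappa_q$ is odd,
$$
b_q\cdot\nabla F(y)=-\alpha\sum_{i<j}\kappa_q(y^i-y^j)\cdot(\nabla\varphi(y^i)-\nabla\varphi(y^j)).
$$
As $\|\kappa_q(z)\|\leq1/\|z\|$, we get $|\frac12\Delta F+b_q\cdot\nabla F|\leq C/r^2$. Also $\|\nabla F\|\leq C/r$ and $F(x)=0$. By the It\^o formula and the Burkholder-Davis-Gundy inequality, $\E^q_x[\sup_{s\leq t}F(X_s)^4]\leq Ct^2/r^4$ for $t\leq r^2$. Hence $\PP^q_x(\sup_{s\leq t}F(X_s)\geq1)\leq Ct^2/r^4$ for all $t$.

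As long as $F(X)<1$, every particle lies in $\cup_jB(x^j,r)$. By continuity, it stays in one connected component of this set, whose diameter is at most $2Nr$. This gives the bound, after changing $r$ by a constant factor. By the Markov property at the multiples of $h$, the modulus of continuity of $X$ on $[0,T]$ at scale $h$ exceeds $3r$ with probability at most $C(T/h+1)h^2/r^4$. Tightness follows.
\end{proof}

\begin{prop}\label{limit}
Let $x\in E$ and $\PP\in\cP(x)$. The following holds under $\PP$.

(a) Almost surely, $\bp(X_t)=\Sigma_t$ for a.e.\ $t$.

(b) Almost surely, $\Sigma$ is nondecreasing and right-continuous.

(c) If $N<k_0$, then $R_{\NN}(X)$ is a squared Bessel process of dimension $d(N)$. If $N\geq k_0$, then $\PP(R_{\NN}(X_t)>0)\leq R_{\NN}(x)/(2t)$ for all $t>0$.

(d) If $\sigma$ is stable and $x\in\Lambda_\sigma$, then $X$ solves \eqref{EDSm} until it leaves $\Lambda_\sigma$.
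\end{prop}

\begin{proof}
\emph{Step 1.} Let $X^n$ solve \eqref{EDSq} with $q_n\to1$ and $x_n\to x$, and assume that its law tends to $\PP$. With the convention $q_n(0)=0$, put
$$
Q^{n,ij}_t=\int_0^tq_n(\|X^{n,i}_s-X^{n,j}_s\|)\dd s,\qquad M^{n,K}_t=\int_0^t\nabla R_K(X^n_s)\cdot\dd B_s.
$$
The $Q^{n,ij}$ are $1$-Lipschitz. Along a subsequence, $(X^n,B,Q^n)$ thus converges in law to some $(X,B,Q)$, and $B$ is a Brownian motion in the filtration of this triple. By \cite[Theorem 2.2]{kp}, the $M^{n,K}$ converge jointly with it to $M^K=\int_0^\cdot\nabla R_K(X_s)\cdot\dd B_s$. By Skorokhod's representation, we may assume that all these convergences are almost sure. We have $\dd\langle M^K\rangle_t=4R_K(X_t)\dd t$. Moreover $\dd Q^{ij}_t=q^{ij}_t\dd t$, where $q^{ij}_t\in[0,1]$, and $q^{ij}_t=1$ for a.e.\ $t$ such that $X^i_t\neq X^j_t$.

We have $\nabla_{x^i}R_K=2(x^i-S_K)\indiq_{\{i\in K\}}$ and $\frac12\Delta R_K=2(|K|-1)$. We apply the It\^o formula to $R_K(X^n)$, symmetrize and let $n\to\infty$. On every compact time interval during which $X\in G_K$, this gives
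\begin{equation}\label{ito}
\dd R_K(X_t)=\dd M^K_t+\big(a^K_t+e_K(X_t)\big)\dd t,\qquad a^K_t=2(|K|-1)-\alpha\sum_{i,j\in K,\ i\neq j}q^{ij}_t,
\end{equation}
where
$$
e_K(y)=-\frac\alpha{|K|}\sum_{i,l\in K}\sum_{j\notin K}(y^i-y^l)\cdot\big(\kappa(y^i-y^j)-\kappa(y^l-y^j)\big).
$$
Since $\|\kappa(z)-\kappa(z')\|=\|z-z'\|/(\|z\|\|z'\|)$, we have $|e_K|\leq C_UR_K$ on every $U\Subset G_K$.

Fix a sequence of sets $U\Subset G_K$ that exhausts $G_K$. A \emph{$K$-window} is an interval $[s,\tau)$, where $s\in\QQ_+$ and $\tau=\inf\{t\geq s:X_t\notin U\}$ for one of these sets. There are countably many $K$-windows, and they cover $\{t:X_t\in G_K\}$.

\vip
\emph{Step 2.} Fix a $K$-window and write $Z=R_K(X)$. For $\phi_\eta(r)=\eta(1-e^{-r/\eta})$ and $t\geq s$,
$$
\phi_\eta(Z_{t\wedge\tau})-\phi_\eta(Z_s)=\int_s^{t\wedge\tau}e^{-Z_u/\eta}\dd M^K_u+\int_s^{t\wedge\tau}e^{-Z_u/\eta}\Big(a^K_u+e_K(X_u)-\frac{2Z_u}\eta\Big)\dd u.
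$$
Let $\eta\to0$. The left-hand side tends to $0$, and so does the bracket $4\int Z_ue^{-2Z_u/\eta}\dd u$ of the martingale term. By dominated convergence, $\int_s^{t\wedge\tau}\indiq_{\{Z_u=0\}}a^K_u\dd u=0$ for all $t$. Therefore, almost surely,
\begin{equation}\label{zero}
\hbox{for a.e.\ $t$,}\qquad a^L_t=0\quad\hbox{for every block $L$ of $\bp(X_t)$}.
\end{equation}
But $a^L_t\geq d(|L|)$, which is positive when $2\leq|L|<k_0$. This proves (a).

\vip
\emph{Step 3.} Let $K$ be heavy, with $k$ elements. When $X_t\in G_K$, the set $K$ is a union of blocks of $\bp(X_t)$, of sizes $m_1,\dots,m_\ell$, say. We use \eqref{zero} for the pairs inside a block, and $q^{ij}_t=1$ for the other pairs. For a.e.\ such $t$, we find
$$
a^K_t=2(k-1)-\sum_{p=1}^\ell2(m_p-1)-\alpha\sum_{p=1}^\ell m_p(k-m_p)\leq(\ell-1)(2-\alpha k)\leq0,
$$
because $k-m_p\geq\ell-1$ and $\alpha k\geq2$. By \eqref{ito}, $e^{-C_Ut}R_K(X_t)$ is a nonnegative local supermartingale on each $K$-window. Once it vanishes, it therefore stays at $0$ until the end of the window.

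Suppose that some heavy set $L$ satisfies $R_L(X_t)=0$ and that $t^*=\inf\{u\geq t:R_L(X_u)>0\}$ is finite. The block $K\supset L$ of $\bp(X_{t^*})$ is heavy, and $t^*$ lies in a $K$-window. So $R_K(X)$, and hence $R_L(X)$, vanishes on a right neighborhood of $t^*$, a contradiction. Thus $\Sigma$ is nondecreasing. By \eqref{usc}, it is right-continuous. This proves (b).

\vip
\emph{Step 4.} Take $K=\NN$, so that $G_K=E$ and $e_K=0$, and write $Z=R_K(X)$. If $N<k_0$, then $a^K=d(N)$ a.e.\ by (a), and \eqref{ito} is the squared Bessel equation. If $N\geq k_0$, then $a^K\leq0$ a.e., and the It\^o formula shows that $\exp(-Z_s/(2(t-s)))$, $s\in[0,t)$, is a submartingale. Letting $s\uparrow t$ gives $\PP(Z_t=0)\geq\exp(-Z_0/(2t))$, whence (c).

Finally, the interactions inside the blocks of $\sigma$ cancel in $\Pi_\sigma b_n$, which therefore converges locally uniformly on $G_\sigma$. We pass to the limit in the equation for $\Pi_\sigma X^n$. Since $X=\Pi_\sigma X$ by (b), we obtain (d).
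\end{proof}

\section{Construction of the process}\label{secconstr}

\subsection{Uniform Muckenhoupt bounds}
In this subsection and the next, $\sigma$ is a fixed stable partition, and we drop it from the notation $V,\cX,\Pi,\bm,\mu,\cE,\cF$. For $q$ a cutoff or $q\equiv1$, let
$$
w_q(x)=\prod_{i<j,\ i\not\sim_\sigma j}g_q(\|x^i-x^j\|),\qquad x\in V.
$$
For $q\equiv 1$, this is $\bm$. By \eqref{gq}, we have $c\leq w_q\leq C\bm$ on bounded sets, with constants independent of $q$. If $q$ is a cutoff, then $w_q$ is smooth, $b_q$ maps $V$ into $V$, and $b_q=\frac12\nabla\log w_q$ on $V$.

\begin{lemma}\label{A1}
Each $z\in\cX$ has a neighborhood in $V$ on which every $w_q$ coincides with an $A_1$ weight on $V$. Neither the neighborhood nor the $A_1$ constant depends on $q$.
\end{lemma}

\begin{proof}
Let $\hat w_q$ be the product of the $g_q(\|x^i-x^j\|)$ over the pairs $i<j$ that lie in a common light block of $\bp(z)$. The other pairs appearing in $w_q$ satisfy $z^i\neq z^j$. By \eqref{gq}, $w_q/\hat w_q$ is thus bounded above and below near $z$, uniformly in $q$. So it is enough to bound the $A_1$ constant of $\hat w_q$.

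Consider a ball $B(x,r)$ of $V$ and put $l_{ij}=\|x^i-x^j\|+2r$. For $y$ in this ball, $\|y^i-y^j\|\leq l_{ij}\leq\|y^i-y^j\|+4r$. Setting $h_{ij}=1+4r/\|y^i-y^j\|$ and $c=\prod g_q(l_{ij})$, we deduce from \eqref{gq} that
$$
c\leq\hat w_q(y)\leq c\prod h_{ij}^{2\alpha},
$$
the products running over the same pairs as in $\hat w_q$. It remains to bound the mean of $\prod h_{ij}^{2\alpha}$ over the ball. We may replace the ball by a product of discs of radius $r$, one for each block of $\sigma$, and treat the light blocks of $\bp(z)$ separately. For such a block $K$, of size $k\geq2$,
$$
\prod_{i<j\ \mathrm{in}\ K}h_{ij}^{2\alpha}=\prod_{i\in K}\ \prod_{j\in K\setminus\{i\}}h_{ij}^{\alpha}\leq\frac1k\sum_{i\in K}\ \prod_{j\in K\setminus\{i\}}h_{ij}^{\alpha k}.
$$
Since $\alpha k<2$, the mean of $h_{ij}^{\alpha k}$ as $y^j$ ranges over a disc of radius $r$ is bounded, uniformly in $y^i$, in the disc and in $r$. Integrating first in the $y^j$, $j\neq i$, ends the proof.
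\end{proof}

\subsection{The motion between two coalescences}
For $\lambda>0$ and $f\in L^2(\mu)$, let $\cG_\lambda f$ be the unique $u\in\cF$ such that
\begin{equation}\label{res}
\cE(u,\varphi)+\lambda\int u\varphi\,\dd\mu=\int f\varphi\,\dd\mu\qquad\hbox{for all }\varphi\in C^\infty_c(\cX).
\end{equation}

\begin{prop}\label{resolvent}
For $f\in C_c(\cX)$, the function $\cG_\lambda f$ has a bounded continuous version on $\cX$. For all $x\in\cX$ and all $\PP\in\cP(x)$, this version satisfies
$$
\E\Big[\int_0^\zeta e^{-\lambda t}f(X_t)\dd t\Big]=\cG_\lambda f(x).
$$
\end{prop}

\begin{proof}
By linearity and uniform approximation, we may assume that $f$ is smooth and $0\leq f\leq1$. Let $X^n$ solve \eqref{EDSq} with $q_n\to1$ and $x_n\to x$, with law tending to $\PP$, and write $w_n=w_{q_n}$. Choose smooth sets $U_1\Subset U_2\Subset\cdots$, open in $V$, with union $\cX$. For a continuous path $\omega$ in $V$, put
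$$
F_k(\omega)=\int_0^{\tau_{U_k}(\omega)}e^{-\lambda t}f(\omega_t)\dd t\in[0,1/\lambda].
$$
Let $Y^n$ solve $\dd Y_t=\Pi\dd B_t+b_n(Y_t)\dd t$ in $V$, and set $u_{k,n}(y)=\E_y[F_k(Y^n)]$. The generator of $Y^n$ is $(2w_n)^{-1}\mathrm{div}(w_n\nabla\cdot)$. Classically, $u_{k,n}$ is smooth in $U_k$, vanishes outside, belongs to $H^1_0(U_k)$ and satisfies
\begin{equation}\label{weak}
\int\Big(\frac12\nabla u_{k,n}\cdot\nabla\varphi+\lambda u_{k,n}\varphi\Big)w_n\,\dd y=\int f\varphi\,w_n\,\dd y\qquad\hbox{for all }\varphi\in H^1_0(U_k).
\end{equation}

\emph{Step 1: equicontinuity.} Let $z\in U_k$, and let $B(z,r)\Subset U_k$ lie in the neighborhood given by Lemma~\ref{A1}. Let $\tau$ be the exit time of $Y^n$ from this ball, and $h(y)=\E_y[u_{k,n}(Y^n_\tau)]$. Then $0\leq h\leq1/\lambda$ and $\mathrm{div}(w_n\nabla h)=0$ in the ball. Since $\sum_ib^i_n=0$, the orthogonal projection of $Y^n$ on the plane $V_{\{\NN\}}$ is a standard Brownian motion, so $\E_y[\tau]\leq r^2/2$. By Dynkin's formula,
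$$
|u_{k,n}(y)-h(y)|=\Big|\E_y\int_0^\tau(f-\lambda u_{k,n})(Y^n_t)\dd t\Big|\leq r^2/2.
$$
By (M1) in Appendix~\ref{app}, there are $C,\gamma>0$, independent of $k$ and $n$, such that
\begin{equation}\label{hold}
\osc_{B(z,r')}u_{k,n}\leq C\lambda^{-1}(r'/r)^\gamma+r^2\qquad\hbox{for all }r'<r.
\end{equation}
Along a subsequence, for every $k$, $u_{k,n}$ thus converges locally uniformly on $U_k$ to some $u_k$, which we extend by $0$. The sequence $u_k$ increases to a function $u\leq1/\lambda$, which is continuous on $\cX$ by \eqref{hold}.

\vip
\emph{Step 2: $u=\cG_\lambda f$ a.e.} Taking $\varphi=u_{k,n}$ in \eqref{weak} gives
$$
\int\Big(\frac12\|\nabla u_{k,n}\|^2+\lambda u_{k,n}^2\Big)w_n\,\dd y\leq\lambda^{-1}\int fw_n\,\dd y\leq C,
$$
with $C$ independent of $k$ and $n$. Fix $k$, and let $\xi$ be a weak limit point of $\sqrt{w_n}\nabla u_{k,n}$ in $L^2(\dd y)$. On $U_k$, we have $w_n^{-1/2}\to\bm^{-1/2}$ a.e.\ and boundedly. Hence $u_k\in H^1(V)$ and $\nabla u_k=\bm^{-1/2}\xi$. In particular, $\int(\frac12\|\nabla u_k\|^2+\lambda u_k^2)\dd\mu\leq C$. The support of $u_k$ is compact in $\cX$. A partition of unity, Lemma~\ref{A1} with $q\equiv1$, and (M2) show that $u_k\in\cF$.

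By dominated convergence, $\sqrt{w_n}\to\sqrt\bm$ in $L^2(U_k)$. So we can pass to the limit in \eqref{weak}, and $u_k$ satisfies \eqref{res} for $\varphi\in C_c^\infty(U_k)$. Being bounded in $\cF$, the sequence $u_k$ converges weakly in $\cF$ to $u$, and $u$ satisfies \eqref{res}.

\vip
\emph{Step 3: comparison of $\Pi X^n$ with $Y^n$.} Fix $k$. For $\delta$ small, $\Pi y\in U_k$ and $\|y-\Pi y\|\leq\delta$, we claim that
\begin{equation}\label{err}
\|\Pi b_n(y)-b_n(\Pi y)\|\leq C_k\delta .
\end{equation}
Indeed, the pairs inside a block of $\sigma$ contribute to neither term, and a pair of singletons contributes equally to both. Any other pair involves a heavy block and a different block. The distance between these is bounded below on $U_k$, and \eqref{err} follows from the local $C^1$ bounds on $\kappa_n$.

Fix $T>0$. Let $\tau$ be the exit time of $\Pi X^n$ from $U_k$, let $\tau'=\inf\{t:\|X^n_t-\Pi X^n_t\|\geq\delta\}$, and put
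$$
\beta_t=\big(\Pi b_n(X^n_t)-b_n(\Pi X^n_t)\big)\indiq_{\{t<\tau\wedge\tau'\wedge T\}}.
$$
By Girsanov's theorem, $\tilde B=B+\int_0^\cdot\beta_t\dd t$ is a Brownian motion under a probability whose density $L$ satisfies $\E|L-1|\leq(e^{C_k^2\delta^2T}-1)^{1/2}$. Until $\tau\wedge\tau'\wedge T$, the process $\Pi X^n$ coincides with the solution $Y^n$ driven by $\tilde B$ and started at $\Pi x_n$. Therefore
$$
\big|\E[F_k(\Pi X^n)]-u_{k,n}(\Pi x_n)\big|\leq\lambda^{-1}\Big((e^{C_k^2\delta^2T}-1)^{1/2}+\mathrm{Prob}(\tau'\leq T)+e^{-\lambda T}\Big).
$$
Under $\PP$, the process stays in $V$ by Proposition~\ref{limit}-(b). Hence $\mathrm{Prob}(\tau'\leq T)\to0$ as $n\to\infty$, and the law of $\Pi X^n$ tends to $\PP$. Letting $n\to\infty$, then $\delta\to0$, then $T\to\infty$, we get $\E[F_k(\Pi X^n)]\to u_k(x)$ whenever $x\in U_k$.

If $\omega_n\to\omega$, then $F_k(\omega)\leq\liminf F_k(\omega_n)\leq\limsup F_k(\omega_n)\leq F_{k+1}(\omega)$, because $U_k$ is open and its closure lies in $U_{k+1}$. Thus $\E[F_k(X)]\leq u_k(x)\leq\E[F_{k+1}(X)]$. We conclude by letting $k\to\infty$, since $\tau_{U_k}\uparrow\zeta$.
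\end{proof}

\subsection{Uniqueness of the limit}
We do not know yet that limit points are Markovian. The following lemma is a substitute.

\begin{lemma}\label{cond}
Let $A\subset E$ be Borel, and let $\Phi:\Omega\to\rr$ and $g:A\to\rr$ be bounded and Borel. Assume that $\int\Phi\,\dd\QQ=g(y)$ for all $y\in A$ and all $\QQ\in\cP(y)$. Then for all $x\in E$, $\PP\in\cP(x)$ and $s\geq0$,
$$
\E[\Phi(X_{s+\cdot})\,|\,\cM_s]=g(X_s)\qquad\hbox{a.s.\ on }\{X_s\in A\}.
$$
\end{lemma}

\begin{proof}
Let $\PP=\lim\PP^{q_n}_{x_n}$. Under $\PP^{q_n}_{x_n}$, the pair $(X_{\cdot\wedge s},\PP^{q_n}_{X_s})$ takes values in the product of $\Omega$ and the space of probability measures on $\Omega$. These pairs are tight by Lemma~\ref{tight}. Let $(X',\QQ')$ be a limit in law along a subsequence. By Skorokhod's representation, $\QQ'\in\cP(X'_s)$ a.s. The Markov property of \eqref{EDSq} gives, in the limit,
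$$
\E[\Psi(X_{\cdot\wedge s})\Phi'(X_{s+\cdot})]=\E\Big[\Psi(X')\int\Phi'\dd\QQ'\Big]
$$
for bounded continuous $\Psi$ and $\Phi'$, and hence for bounded Borel ones. Take $\Phi'=\Phi$, and $\Psi$ vanishing outside $\{X_s\in A\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{process}]
\emph{Step 1.} Suppose that $\cP(y)$ is a singleton $\{\PP_y\}$ for all $y$ in some set $A$. By tightness, $\PP^{q_n}_{y_n}\to\PP_y$ whenever $q_n\to1$ and $y_n\to y\in A$. Moreover, $y\mapsto\PP_y$ is continuous on $A$. Indeed, if $y_n\to y$ in $A$, we can choose $q_n\to1$ so that the Prokhorov distance between $\PP^{q_n}_{y_n}$ and $\PP_{y_n}$ tends to $0$.

\vip
\emph{Step 2.} We show by downward induction on the stable partition $\sigma$ that $\cP(x)$ is a singleton for $x\in\cX_\sigma$. So assume that this holds on $\partial\cX_\sigma$, which is empty when $\sigma$ is maximal. Let $x\in\cX_\sigma$ and $\PP\in\cP(x)$. Take $f_1,\dots,f_m\in C_c(\cX_\sigma)$, extended by $0$. After $\zeta$, the process stays in $\partial\cX_\sigma$, where these functions vanish. Proposition~\ref{resolvent} and Lemma~\ref{cond}, used repeatedly, give
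\begin{equation}\label{iter}
\int_{\rr_+^m}e^{-\sum_i\lambda_it_i}\,\E\Big[\prod_{i=1}^mf_i(X_{t_1+\dots+t_i})\Big]\dd t_1\cdots\dd t_m=\cG_{\lambda_1}\big(f_1\,\cG_{\lambda_2}(f_2\cdots\cG_{\lambda_m}f_m)\big)(x).
\end{equation}
The integrand is continuous. So \eqref{iter} determines the finite-dimensional laws of $X$ killed at $\zeta$, and, the paths being continuous, the law of $(\zeta,X_{\cdot\wedge\zeta})$.

Let $\zeta_m=2^{-m}\lceil2^m\zeta\rceil$. On $\{\zeta<\infty\}$, we have $X_{\zeta_m}\in\partial\cX_\sigma$. We apply Lemma~\ref{cond}, with $A=\partial\cX_\sigma$, at each possible value of $\zeta_m$. For bounded continuous $\Psi$ and $\Phi$, we get
$$
\E\big[\Psi(\zeta,X_{\cdot\wedge\zeta})\Phi(X_{\zeta_m+\cdot});\ \zeta<\infty\big]=\E\big[\Psi(\zeta,X_{\cdot\wedge\zeta})\E_{X_{\zeta_m}}[\Phi];\ \zeta<\infty\big].
$$
By Step 1, we may let $m\to\infty$. Thus, given $(\zeta,X_{\cdot\wedge\zeta})$, the law of $X_{\zeta+\cdot}$ is $\PP_{X_\zeta}$ on $\{\zeta<\infty\}$. This determines $\PP$.

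\vip
\emph{Step 3.} Convergence and continuity now follow from Step 1, and the Markov property from Lemma~\ref{cond}. The strong Markov property follows from the continuity of the paths and of $x\mapsto\PP_x$. Points (i) and (iv) are contained in Proposition~\ref{limit}. Point (ii) follows from Propositions~\ref{resolvent} and \ref{limit}-(d).

For (iii), let $\cG'_\lambda$ be the resolvent of a $KS(\theta,N)$-process, with expectations $\E'_x$, and let $f\in C_c(\cX_\bo)$. Then $\cG'_\lambda f=\cG_\lambda f$ a.e. For $x\in\Lambda_\bo$, the marginals have densities, so
$$
\cG'_\lambda f(x)=\lim_{s\to0}e^{-\lambda s}\E'_x[\cG'_\lambda f(X_s)]=\lim_{s\to0}e^{-\lambda s}\E'_x[\cG_\lambda f(X_s)]=\cG_\lambda f(x),
$$
because $\cG_\lambda f$ is bounded and continuous. At each fixed time, this process is a.s.\ dead or in $\Lambda_\bo$. By its Markov property, it therefore satisfies \eqref{iter}, which determines its law.
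\end{proof}

\section{A Girsanov comparison}\label{secgir}

For a partition $\rho$, let $\PP^\rho_x$ be the law under which the subsystems $(X^i)_{i\in K}$, $K\in\rho$, are independent, each being the process of Theorem~\ref{process} with $|K|$ particles and the same $\alpha$. A singleton is a Brownian motion. Note that $k_0$ and $d$ depend only on $\alpha$. Brownian scaling by a factor $c$ turns the cutoff $q$ into $q(\cdot/c)$. Hence, for $z,z'\in V_\rho$ and $c>0$,
\begin{equation}\label{inv}
\hbox{under $\PP^\rho_x$, the process $(z'+c(X_{t/c^2}-z))_{t\geq0}$ has law $\PP^\rho_{z'+c(x-z)}$}.
\end{equation}

\begin{lemma}\label{girsanov}
Let $U\Subset G_\rho$ and $T>0$. There is $C$ such that
$$
C^{-1}\PP^\rho_x(A)\leq\PP_x(A)\leq C\,\PP^\rho_x(A)
$$
for all $x\in U$ and every countable union $A$ of events of the form $A_t\cap\{t<\tau_U\}$, with $t\leq T$ and $A_t\in\cM_t$.
\end{lemma}

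\begin{proof}
Fix $q_n\to1$. Write $b_n=b_n^\rho+\nabla v_n$, where $b_n^\rho$ retains the interactions inside the blocks of $\rho$, and $v_n(y)=\frac12\sum_{i<j,\ i\not\sim_\rho j}\log g_n(\|y^i-y^j\|)$. By the Girsanov theorem and the It\^o formula, the density on $\cM_t$ of $\PP^{q_n}_x$ with respect to the law of the system with drift $b_n^\rho$ is
$$
\exp\Big(v_n(X_t)-v_n(x)-\int_0^t\Big(\frac12\Delta v_n+\frac12\|\nabla v_n\|^2+b^\rho_n\cdot\nabla v_n\Big)(X_s)\dd s\Big).
$$
On $U$, the functions $v_n$, $\nabla v_n$ and $\Delta v_n$ are bounded uniformly in $n$. So is
$$
b_n^\rho\cdot\nabla v_n(y)=\alpha^2\sum_{K\in\rho}\ \sum_{i<j\ \mathrm{in}\ K}\ \sum_{l\notin K}\kappa_n(y^i-y^j)\cdot\big(\kappa_n(y^i-y^l)-\kappa_n(y^j-y^l)\big),
$$
since the first factor has norm at most $1/\|y^i-y^j\|$, and the second at most $C\|y^i-y^j\|$. The density therefore lies in $[C^{-1},C]$ on $\{t<\tau_U\}$, for all $t\leq T$.

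The set $\{t<\tau_U\}$ is open in $C([0,t],E)$. By Theorem~\ref{process}, the resulting inequalities pass to the limit for nonnegative bounded continuous functionals vanishing outside this set. They then extend to its Borel subsets. A finite union of such events becomes a disjoint union of events of the same form if we order the times and remove the earlier events from the later ones. Countable unions follow by monotone convergence.
\end{proof}

For $\Gamma$ a countable union of compact sets, $O$ open and $T>0$, we set
$$
\cH(\Gamma,O,T)=\{X_t\in\Gamma\hbox{ for some }t<T\wedge\tau_O\}.
$$
This is the union, over rational $t<T$, of the events $\{X([0,t])\cap\Gamma\neq\emptyset\}\cap\{t<\tau_O\}$. So Lemma~\ref{girsanov} applies to it when $O\subset U$.

\section{Hitting estimates}\label{sechit}

\begin{lemma}\label{hit}
Let $z\in E$, $\rho=\bp(z)$, and let $O$ be an open neighborhood of $z$. As $y\to z$,

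(a) $\PP_y(\cH(V_{\bs(z)},O,1))\to1$;

(b) $\PP_y(\cH(\Lambda_\rho,O,1))\to1$, provided that $D(\rho)<2$.
\end{lemma}

\begin{proof}
Put $H=V_{\bs(z)}$ in case (a) and $H=V_\rho$ in case (b), and let $T_H$ be the hitting time of $H$. We first check that $T_H\to0$ in probability under $\PP^\rho_y$.

By Theorem~\ref{process}-(i),(iv), applied to each heavy block of $\rho$, the time $T'$ by which all these blocks have collapsed tends to $0$ in probability, and they stay collapsed. This settles (a), as well as (b) when $D(\rho)=0$. Now let $0<D(\rho)<2$, and let $Z$ be the sum of the $R_K(X)$ over the light blocks of $\rho$. By Proposition~\ref{limit}-(c) and (B1), $Z$ is a squared Bessel process of dimension $D(\rho)$. It is independent of $T'$, and $Z_0\to0$, so $Z_{T'}\to0$ in probability. By (B2) and scaling, the first zero of $Z$ after $T'$, which is $T_H$, tends to $0$ in probability.

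Let $U\Subset O\cap G_\rho$ be a ball centered at $z$. For $t<1$, Lemma~\ref{girsanov} gives
$$
\PP_y(T_H>t\hbox{ or }\tau_U\leq t)\leq\PP_y(\tau_U\leq t)+C\,\PP_y^\rho(T_H>t).
$$
Let $y\to z$, and then $t\to0$, using Lemma~\ref{tight}. To conclude in case (b), note that $V_\rho\cap U\subset\Lambda_\rho$.
\end{proof}

\begin{lemma}\label{access}
Let $\sigma$ be stable, and let $W\subset O$ be open subsets of $E$ such that $O\cap V_\sigma$ is connected and $W\cap V_\sigma\neq\emptyset$. Then $\PP_x(X_1\in W,\ \tau_O>1)>0$ for all $x\in O\cap\cX_\sigma$.
\end{lemma}

\begin{proof}
By Theorem~\ref{process}-(i) and Fubini's theorem, $\PP_x(X_s\in\Lambda_\sigma,\ \tau_O>s)>0$ for some $s\in(0,1)$. The set $O\cap\Lambda_\sigma$ is obtained from $O\cap V_\sigma$ by removing finitely many subspaces of codimension $2$. It is therefore open in $V_\sigma$, connected, and meets $W$. On this set, $X$ is a Brownian motion of $V_\sigma$ with a smooth drift, by \eqref{EDSm}. So it follows any given path in $O\cap\Lambda_\sigma$ closely with positive probability. We conclude by the Markov property at time $s$.
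\end{proof}

We now fix three partitions such that
\begin{equation}\label{triple}
\sigma\hbox{ is stable},\qquad\sigma\leq\pi<\rho,\qquad D(\pi)<2.
\end{equation}
We put $\Gamma=\Lambda_\pi\cup\partial\cX_\sigma$ and, for $z\in\Lambda_\rho$ and $r>0$,
\begin{align*}
\sS(z,r)&=\{y\in V_\sigma:\ \Pi_\rho y=z,\ \|y-z\|=r\},\\
O(z,r)&=\{y\in E:\ \|\Pi_\rho y-z\|<r,\ r/2<\|y-\Pi_\rho y\|<2r\}\subset B(z,3r).
\end{align*}

\begin{prop}\label{scale}
Assume \eqref{triple}, and let $\cK\subset\Lambda_\rho$ be compact. There are $r_0,p>0$ such that
$$
\PP_x\big(\cH(\Gamma,O(z,r),2)\big)\geq p\qquad\hbox{for all }z\in\cK,\ r\leq r_0,\ x\in\sS(z,r).
$$
\end{prop}

\begin{proof}
Choose $r_0$ so that $U=\cup_{z\in\cK}B(z,3r_0)\Subset G_\rho$, and fix $z_0\in\cK$.

\vip
\emph{Step 1: one scale.} Put $\sS=\sS(z_0,r_0)$ and $O=O(z_0,r_0)$. We show that $\PP_y(\cH(\Gamma,O,2))\geq p_0>0$ for all $y\in\sS$. As $\sS$ is compact, it is enough to find a positive lower bound near each $x\in\sS$.

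If $x\in\partial\cX_\sigma$, then $V_{\bs(x)}\subset\partial\cX_\sigma\subset\Gamma$, and Lemma~\ref{hit}-(a) applies.

Suppose that $x\in\cX_\sigma$. Since $V_\rho\subsetneq V_\pi$, the set $O$ meets $V_\pi$, and hence its dense subset $\Lambda_\pi$. By Lemma~\ref{hit}-(b), there is an open set $W\subset O$, meeting $\Lambda_\pi\subset V_\sigma$, such that $\PP_y(\cH(\Lambda_\pi,O,1))\geq1/2$ for $y\in W$. By the Markov property, for all $y$,
$$
\PP_y(\cH(\Gamma,O,2))\geq\tfrac12\PP_y(X_1\in W,\ \tau_O>1).
$$
The set $O\cap V_\sigma$ is the product of a ball of $V_\rho$ and a spherical shell of dimension at least $2$, so it is connected. By Lemma~\ref{access}, the right-hand side is positive at $y=x$. It is lower semicontinuous in $y$, because the event is open in $\Omega$ and $y\mapsto\PP_y$ is continuous.

\vip
\emph{Step 2: all scales.} By Lemma~\ref{girsanov}, $\PP^\rho_y(\cH(\Gamma,O,2))\geq p_0/C$ for $y\in\sS$. Let $z\in\cK$ and $c=r/r_0\leq1$. The map $y\mapsto z+c(y-z_0)$ sends $\sS$ onto $\sS(z,r)$ and $O$ onto $O(z,r)$. On $O$, it preserves patterns: both $O$ and its image lie in $G_\rho$, and differences within a block of $\rho$ are multiplied by $c$. Whether a point belongs to $\Gamma$ depends only on its pattern. By \eqref{inv}, we get
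$$
\PP^\rho_x\big(\cH(\Gamma,O(z,r),2c^2)\big)\geq p_0/C\qquad\hbox{for }x\in\sS(z,r).
$$
A second use of Lemma~\ref{girsanov} gives the result, with $p=p_0/C^2$.
\end{proof}

\section{Conclusion}\label{secconc}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: first hitting times.} Assume \eqref{triple}. Let the process start outside $V_\rho$, and let $T$ be the hitting time of $V_\rho$. We claim that $\cZ_\pi$ accumulates at $T$ from the left, a.s.\ on
$$
A=\{T<\infty,\ X_T\in\Lambda_\rho,\ \Sigma_{T-}=\sigma\}.
$$
It suffices to work on the event $A_\cK\subset A$ where $X_T$ lies in the interior, relative to $V_\rho$, of a given compact set $\cK\subset\Lambda_\rho$. Let $T_n=\inf\{t:\|X_t-\Pi_\rho X_t\|\leq2^{-n}\}$ and
$$
A_n=\{X_t\in\Gamma\hbox{ for some }t\in[T_n,T_{n+1})\}\in\cM_{T_{n+1}}.
$$
For $n$ large, Proposition~\ref{scale} and the strong Markov property show that
$$
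\PP_x(A_n\,|\,\cM_{T_n})\geq p\qquad\hbox{on }\{T_n<\infty,\ X_{T_n}\in V_\sigma,\ \Pi_\rho X_{T_n}\in\cK\}.
$$
On $A_\cK$, we have $T_n\uparrow T$, and the last event occurs for all large $n$. By L\'evy's conditional Borel-Cantelli lemma, infinitely many $A_n$ occur, a.s.\ on $A_\cK$. But on $A$, the process avoids $\partial\cX_\sigma$ just before $T$. So these visits to $\Gamma$ are eventually visits to $\Lambda_\pi$, which proves the claim.

\vip
\emph{Step 2: accumulation from the left.} By the Markov property, the conclusion of Step 1 holds a.s.\ for the process restarted at every rational time and for every triple \eqref{triple}. Let $t>0$ be arbitrary, put $\sigma=\Sigma_{t-}$ and $\rho=\bp(X_t)$, and let $\pi$ satisfy \eqref{triple}. For $\eta$ small, $X$ stays in $G_\rho\cap\cX_\sigma$ during $[t-\eta,t)$. At a.e.\ time of this interval, the pattern is $\sigma<\rho$. By continuity, there is a rational $s\in(t-\eta,t)$ with $X_s\notin V_\rho$. The first time $T$ after $s$ at which $X\in V_\rho$ satisfies $T\leq t$, $X_T\in\Lambda_\rho$ and $\Sigma_{T-}=\sigma$. So $\cZ_\pi$ meets $(s,t)$. As $\eta$ is arbitrarily small, $\cZ_\pi$ accumulates at $t$ from the left.

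\vip
\emph{Step 3: point (ii).} Let $t$ be a jump time, so that $\sigma=\Sigma_{t-}<\Sigma_t\leq\bp(X_t)$. Some heavy block of $\Sigma_t$ is a union of several blocks of $\sigma$. Either one of these is heavy, or they are at least $k_0$ singletons. In both cases, there is an elementary merger $\pi$ of $\sigma$ with $\pi\leq\Sigma_t$. It is stable, so $D(\pi)=0$. If $\pi<\bp(X_t)$, then Step 2 provides times $s\uparrow t$ with $\Sigma_s=\pi\neq\Sigma_{t-}$, which is impossible. Hence $\pi=\Sigma_t=\bp(X_t)$.

\vip
\emph{Step 4: point (i).} If $D(\pi)=0$ and $t\in\cZ_\pi$, then by Theorem~\ref{process}-(i), $\cZ_\pi$ contains a.e.\ point of a right neighborhood of $t$. This gives dimension $1$.

Now let $D(\pi)>0$. Let $y\in G_\pi$ be such that $R_K(y)=0$ for the heavy blocks $K$ of $\pi$. Under $\PP^\pi_y$, these blocks stay collapsed. By Proposition~\ref{limit}-(c) and (B1), $R_\pi(X)$ is then a squared Bessel process of dimension $D(\pi)$, and its zero set is described by (B2). By Lemma~\ref{girsanov}, the same description holds $\PP_y$-a.s.\ on $(0,T)$, on the event $\{T<\tau_U\}$, for any $U\Subset G_\pi$ and $T>0$. On this event, the zeros in $(0,T)$ are exactly the points of $\cZ_\pi\cap(0,T)$.

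By (ii), a time $t\in\cZ_\pi$ is not a jump time of $\Sigma$. So there are rationals $s<t<s+T$, and a set $U$ from a fixed countable exhaustion of $G_\pi$, such that $X\in U$ on $[s,s+T]$ and the heavy blocks of $\pi$ are collapsed at time $s$. The Markov property at rational times now shows that $\cZ_\pi=\emptyset$ if $D(\pi)\geq2$, and gives (i) if $D(\pi)<2$.

\vip
\emph{Step 5: point (iii).} The conditions are necessary, by (i), by \eqref{usc}, and because $\bp(X_s)\geq\Sigma_s$ for all $s$. Sufficiency on the left is Step 2. For sufficiency on the right, fix a stable $\sigma\leq\pi$, with $D(\pi)<2$. By symmetry, the measure
$$
\nu_T=\int_{\cX_\sigma}\PP_y(\,\cdot\,\cap\{T<\zeta\})\,\mu_\sigma(\dd y)
$$
on $C([0,T],\cX_\sigma)$ is invariant under time reversal. By Step 2, for $\nu_T$-a.e.\ path, $\cZ_\pi$ accumulates from the left at each $t\in(0,T)$ with $\bp(X_t)>\pi$. It therefore does so from the right as well.

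For $s'<s$, the law of $X_s$ under $\PP_x$, restricted to the event that $X\in\Lambda_\sigma$ on $[s',s]$, is absolutely continuous with respect to $\mu_\sigma$. Indeed, on $\Lambda_\sigma$ the process is a Brownian motion with a locally bounded drift. On the event that, in addition, $X\in\cX_\sigma$ on $[s,s+T]$, the law of $(X_{s+u})_{u\in[0,T]}$ is thus absolutely continuous with respect to $\nu_T$.

Finally, let $t>0$ satisfy $\Sigma_t=\sigma\leq\pi<\bp(X_t)$. By (ii), $\Sigma=\sigma$ in a neighborhood of $t$. By Theorem~\ref{process}-(i), and since $\Lambda_\sigma$ is open in $V_\sigma$, there are rationals $s'<s<t<s+T$ for which both events above occur. Hence $\cZ_\pi$ accumulates at $t$ from the right.

\vip
\emph{Step 6: proof of \eqref{crit}.} The condition is necessary by Step 4 and the monotonicity of $\Sigma$. Conversely, assume that it holds. By Lemma~\ref{hit}-(b), there is an open set $W$, meeting $\Lambda_\pi\subset V_{\bs(x)}$, from which $\Lambda_\pi$ is hit with probability at least $1/2$. By Lemma~\ref{access} with $O=E$, we have $\PP_x(X_1\in W)>0$. The Markov property ends the proof.
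\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
By Theorem~\ref{process}-(iv), $\zeta<\infty$. By Theorem~\ref{main}-(ii), $\bp(X_\zeta)$ is an elementary merger of $\bo$. Let $\pi_K$ consist of $K$ and singletons. The set of $K$-collision times is the union of the $\cZ_\pi$ with $K\in\pi$, and these partitions satisfy $D(\pi)\geq D(\pi_K)=d(|K|)$. So this set is empty if $d(|K|)\geq2$, and has dimension at most $1-d(|K|)/2$ otherwise. In the latter case, Theorem~\ref{main}-(iii) shows that $\cZ_{\pi_K}$ accumulates from the left at every $t\in(0,\zeta]$ with $\bp(X_t)>\pi_K$. This gives the last assertion. It also shows that an open interval containing a $K$-collision time in $(0,\zeta)$ meets $\cZ_{\pi_K}\cap(0,\zeta)$, so Theorem~\ref{main}-(i) gives the dimension.
\end{proof}

\appendix
\section{Toolbox}\label{app}

\subsection{Squared Bessel processes}
See \cite[Chapter XI]{ry}, and \cite{ber} for the range of a subordinator.

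\vip
(B1) A sum of independent squared Bessel processes of nonnegative dimensions is a squared Bessel process, and the dimensions add up.

\vip
(B2) A squared Bessel process of dimension $\delta\geq2$ a.s.\ has no zero at a positive time. If $\delta\in(0,2)$, it a.s.\ hits $0$, and from then on its zero set is the closed range of a stable subordinator of index $1-\delta/2$. In particular, a.s., every open interval that meets the zero set meets it in a set of Hausdorff dimension $1-\delta/2$.

\subsection{Muckenhoupt weights}
A weight $w>0$ on a Euclidean space is in the class $A_1$, with constant $A$, if its mean over each ball is at most $A$ times its essential infimum on that ball. It is then in the class $A_2$, with constant at most $A$.

\vip
(M1) There are $C,\gamma>0$, depending only on $A$ and on the dimension, such that every bounded continuous weak solution of $\mathrm{div}(w\nabla h)=0$ in $B(z,r)$ satisfies
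$$
\osc_{B(z,r')}h\leq C(r'/r)^\gamma\osc_{B(z,r)}h\qquad\hbox{for }r'<r.
$$
This is due to Fabes, Kenig and Serapioni \cite{fks}; see also \cite[Theorems 6.6 and 15.21]{hkm}.

\vip
(M2) The Hardy-Littlewood maximal operator is bounded on $L^2(w)$, see \cite{mu}. By dominated convergence, the standard mollifications of any $v\in L^2(w)$ converge to $v$ in $L^2(w)$. In particular, let $v\in H^1$ have compact support and satisfy $\int(v^2+\|\nabla v\|^2)w<\infty$. Then $v$ is the limit of its mollifications in this weighted Sobolev norm.

\end{document}
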